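\documentclass[11pt,reqno]{article}
\usepackage[utf8]{inputenc}
\usepackage{geometry,amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\SU}{\mathsf{SU}}
\newcommand{\M}{\mathcal{M}_{g,n}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\MCG}{\mathrm{MCG}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fn}{\mathfrak{n}}
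\newcommand{\eqdf}{\stackrel{\mathrm{def}}{=}}

\begin{document}
\title{Unitary Representations of Random 3-Manifold Groups\\ and Hyperbolic Volume}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We count flat $\SU(n)$-connections on the mapping torus $X$ of a long random mapping class. For $n$ large, with high probability there are at least $\exp((\frac{1}{6\pi}-\epsilon)n^{2}\Vol(X))$ isolated irreducible ones. The constant $\frac{1}{6\pi}$ is the exact growth rate of the connections whose characters are close to the regular character along the fibers, counted at subexponential resolution. The same exponent bounds from below the topological entropy of the mapping class on the moduli space of the fiber. The main technical result identifies the large $n$ limit of the sum of the positive Lyapunov exponents of the Atiyah-Bott-Goldman measure, divided by $n^{2}$, with $\frac{1}{6\pi}$ times the growth rate of hyperbolic volume.
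\end{abstract}
\tableofcontents

\section{Introduction}

Fix $g\geq2$, a closed oriented surface $\Sigma_{g}$ of genus $g$, and its fundamental group $\Gamma$. The conjugacy classes of irreducible representations $\Gamma\to\SU(n)$ form a symplectic manifold $\M$. Its normalized symplectic volume $\nu$ is the \emph{Atiyah-Bott-Goldman measure} \cite{AB,Gol84}. Magee \cite{MageeI,MageeII} determined how a $\nu$-random representation behaves as $n\to\infty$: its normalized character converges in mean to that of the regular representation.

The question behind this paper is what takes the place of this picture in dimension three. Here the expected dimension of the moduli space is zero, so volume is replaced by a count. Call a representation \emph{rigid} if it is irreducible and its first cohomology with adjoint coefficients vanishes. Rigid representations are isolated up to conjugacy. How many does a hyperbolic 3-manifold have?

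We study this for random fibered manifolds. Throughout, $\mu$ is a symmetric probability measure on the mapping class group $\MCG$ of $\Sigma_{g}$, whose support is finite and generates $\MCG$. Let $(s_{j})_{j\in\Z}$ be independent with law $\mu$, and let
\[
\phi_{k}\eqdf s_{k}\cdots s_{1}.
\]
We write $X_{\phi}$ for the mapping torus of $\phi$. An event holds \emph{a.a.s.} if its probability tends to $1$ as $k\to\infty$. The manifold $X_{\phi_{k}}$ is a.a.s.\ hyperbolic \cite{Maher}, and Viaggi \cite{Viaggi} proved that $\Vol(X_{\phi_{k}})/k$ converges to a constant $v=v(\mu)>0$. Our main theorem is the following.

\begin{thm}\label{thm:main}
For any $\epsilon>0$ there is $n_{0}$ such that for each $n\geq n_{0}$, a.a.s.\ the group $\pi_{1}(X_{\phi_{k}})$ has at least
\[
\exp\left(\left(\frac{1}{6\pi}-\epsilon\right)n^{2}\,\Vol(X_{\phi_{k}})\right)
\]
conjugacy classes of rigid representations into $\SU(n)$.
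\end{thm}

The constant is exact for the representations that resemble Atiyah-Bott-Goldman ones. To state this, note that a representation of $\pi_{1}(X_{\phi_{k}})$ that is irreducible on $\Gamma$ gives a point $x\in\M$ with $\phi_{k}x=x$. The manifold is made of $k$ blocks, and $\phi_{j}x$ is the restriction of the representation to the fiber in the $j$th block. Fix standard generators of $\Gamma$ and put
\[
\reg(x)\eqdf\sum_{\gamma\neq1}(8g)^{-|\gamma|}\frac{|\tr\,x(\gamma)|^{2}}{n^{2}}\in[0,1].
\]
Let $\dist$ be the quotient metric on $\M$ coming from the Hilbert-Schmidt metric on $\SU(n)^{2g}$. We say that
\begin{itemize}
\item $x$ is \emph{$\eta$-regular} if $\frac{1}{k}\sum_{j=0}^{k-1}\reg(\phi_{j}x)\leq\eta$;
\item $x,x'$ are \emph{$\eta$-distinct} if $\dist(\phi_{j}x,\phi_{j}x')>e^{-\eta k}$ for some $0\leq j\leq k$.
\end{itemize}
Let $\mathcal{R}(n,k,\eta)$ be the largest size of a set of pairwise $\eta$-distinct, $\eta$-regular fixed points of $\phi_{k}$ in $\M$.

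\begin{thm}\label{thm:sharp}
For any $\epsilon>0$, all sufficiently small $\eta>0$, and each $n\geq n_{0}(\epsilon,\eta)$, a.a.s.
\[
\left|\frac{\log\mathcal{R}(n,k,\eta)}{n^{2}\,\Vol(X_{\phi_{k}})}-\frac{1}{6\pi}\right|<\epsilon.
\]
\end{thm}

The fixed points we construct lie in a horseshoe, which gives the next result.

\begin{thm}\label{thm:entropy}
For any $\epsilon>0$ and each $n\geq n_{0}(\epsilon)$, a.a.s.\ the topological entropy of $\phi_{k}$ on $\Hom(\Gamma,\SU(n))/\SU(n)$ is at least $(\frac{1}{6\pi}-\epsilon)n^{2}\Vol(X_{\phi_{k}})$.
\end{thm}

In all three theorems $k\to\infty$ with $n$ fixed. We prove nothing about a single manifold as $n\to\infty$, and we give no upper bound for the number of all rigid representations.

The measure $\nu$ is $\MCG$-invariant, so the derivative of $\phi_{k}$ on $\M$ has Lyapunov exponents with respect to $\nu$. Let $\Lambda_{n}$ be the sum of the positive ones. Volume enters through the following result.

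\begin{thm}\label{thm:lyap}
$\displaystyle\lim_{n\to\infty}\frac{\Lambda_{n}}{n^{2}}=\frac{v}{6\pi}$.
\end{thm}

We now describe the proofs. For fixed $k$, Magee's theorem implies that as $n\to\infty$ the derivative of $\phi_{k}$ converges to the action of $\phi_{k}$ on $H^{1}(\Gamma,\ell^{2}\Gamma)$. The growth of that action is governed by $L^{2}$-torsion, and hence by volume (\S\ref{sec:period}). By subadditivity this gives an upper bound for $\Lambda_{n}$. The difficulty is the lower bound, because $\Lambda_{n}$ is defined with the limits in the other order. The unstable subspace depends on the whole past of the walk, on which large $n$ asymptotics give no information.

We therefore prove that \emph{every} field of Lagrangian subspaces is expanded at nearly the maximal rate, uniformly in $n$ (\S\ref{sec:sum}). The loss in expansion is a harmonic function on each Teichm\"uller disc, so it is negligible in Lebesgue-typical directions. The directions chosen by the walk need not be Lebesgue-typical. To pass from one kind to the other we use a maximum principle, together with the fact that the period operator of $\ell^{2}\Gamma$ extends continuously to the space of ending laminations. This continuity comes from identifying the period operator with a Grunsky matrix.

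To produce fixed points we show that no exponent vanishes (\S\ref{sec:hyp}) and close up orbit segments (\S\ref{sec:horse}). This step works in small rank too. It gives exponentially many rigid representations for every $n\geq2$ if $g\geq3$, and for every $n\geq4$ if $g=2$.

\subsection{Related works I: Volume and torsion growth}

The $L^{2}$-torsion of a hyperbolic 3-manifold is $-\Vol/6\pi$ \cite{LS,Luck}. This is also the source of the constant in the work of Bergeron and Venkatesh \cite{BV} on torsion in homology, and in the upper bound of L\^e \cite{Le} for towers of covers. The order of the torsion subgroup of $H_{1}(X,\Z)$ is the number of components of the space of flat $\mathsf{U}(1)$-connections. Our theorems are a non-abelian counterpart of this circle of ideas, with $n^{2}$ in the role of the degree of a cover.

The study of 3-manifolds built from random walks goes back to Dunfield and Thurston \cite{DT}. Rivin \cite{Rivin} studied homology and volumes of random mapping tori, and exponential torsion growth in cyclic covers of random 3-manifolds is proved in \cite{Baik}. Kojima and McShane \cite{KM} bounded the entropy of $\phi$ on the surface from below by $\Vol(X_{\phi})/(3\pi|\chi(\Sigma_{g})|)$. Theorem \ref{thm:entropy} is an inequality of the same kind for the action on moduli space.

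\subsection{Related works II: Dynamics on moduli spaces}

Goldman's survey \cite{Gol06} describes the dynamics of $\MCG$ on $\M$ and asks about individual pseudo-Anosov elements. Entropy in low-dimensional cases was studied by Fried \cite{Fried} and Cantat \cite{Cantat}. Forni and Goldman \cite{FG} proved mixing of the Teichm\"uller flow extended by $\M$, and Lyapunov exponents of some Veech groups on $\SU(2)$ character varieties are considered in \cite{FGLM}.

Several of our tools are borrowed. The harmonicity in Lemma \ref{lem:N} is the mechanism of the formula of Kontsevich and Forni \cite{Kon,Forni}. The maximum principle in \S\S\ref{ss:trans} is modelled on Furstenberg's arguments for stationary measures \cite{Furst}. The period map of universal Teichm\"uller space and its description by Grunsky matrices are in \cite{NS,TT}. The spanning argument in \S\ref{sec:hyp} is a compact analog of simple length rigidity \cite{BCL}. Finally, \S\ref{sec:horse} adapts Katok's construction of horseshoes \cite{Katok}, and \S\S\ref{ss:upper} adapts the proof of Ruelle's inequality.

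\subsubsection*{Notation}

We put $D\eqdf n^{2}-1$ and $d\eqdf(g-1)D$, so that $\dim\M=2d$. We write $\log^{+}=\max(\log,0)$ and $|A|=(A^{*}A)^{1/2}$. A constant $C$ may depend on $g$ and $\mu$ and may change from line to line. In \S\ref{sec:hyp} and \S\ref{sec:horse}, where $n$ is fixed, it may also depend on $n$. \emph{We always assume $n\geq2$, and $n\geq4$ if $g=2$.}

\section{Background}

\subsection{The Atiyah-Bott-Goldman measure}\label{ss:abg}

The irreducible representations form a connected real analytic manifold that is dense in $\Hom(\Gamma,\SU(n))$, and $T_{x}\M=H^{1}(\Gamma,\Ad\,x)$ \cite{AB,Gol84}. The action of $\MCG$ preserves the symplectic form $\omega$. The theorem of Pickrell and Xia \cite{PX}, applied to $\SU(n)\times\SU(n)$, says that the action on $\M\times\M$ is ergodic. Thus the action on $(\M,\nu)$ is weakly mixing.

By \cite{MageeI,MageeII}, $\frac{1}{n}\int\tr\,x(\gamma)\,d\nu(x)\to0$ for every $\gamma\neq1$. It follows that
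\begin{equation}\label{eq:reg}
\lim_{n\to\infty}\int\reg\,d\nu=0.
\end{equation}
Indeed, all non-trivial conjugacy classes of $\Gamma$ are infinite, so the regular character is an extreme point of the compact convex set of normalized positive definite class functions. Any limit law of $\frac{1}{n}\tr\,x$ has this point as barycenter, and so is a point mass. See also \cite{Dahl}.

\subsection{Hodge norms and period operators}\label{ss:hodge}

Let $\T$ be Teichm\"uller space, with its metric $d_{\T}$ and a base point $o$. Let $V$ be either $\ell^{2}\Gamma$ or the complexified adjoint representation of some $x:\Gamma\to\SU(n)$, and let $H=H^{1}(\Gamma,V)$. In the second case $\tau$ denotes the trace divided by $D$. In the first case $H$ is the space of $L^{2}$ harmonic $1$-forms on the universal cover, all operators and subspaces are $\Gamma$-equivariant, and $\tau$ is the von Neumann trace. In both cases $\|A\|_{2}^{2}\eqdf\tau(A^{*}A)$. A subscript $x$ indicates the second case, when the distinction matters.

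The cup product gives an indefinite Hermitian form $q$ on $H$. Each $Y\in\T$ gives a $q$-orthogonal splitting $H=H_{Y}^{+}\oplus H_{Y}^{-}$ into holomorphic and antiholomorphic forms. The \emph{Hodge norm} is $\|\alpha\|_{Y}^{2}=q(\alpha^{+})-q(\alpha^{-})$. Both summands have $\tau$-dimension $g-1$ if $V=\ell^{2}\Gamma$ or $x$ is irreducible. The Hodge norm is the least $L^{2}$ norm of a closed form in the class, so
\begin{equation}\label{eq:qc}
\|\alpha\|_{Y'}\leq e^{d_{\T}(Y,Y')}\|\alpha\|_{Y}.
\end{equation}
We give $\M$ the Riemannian metric $\|\cdot\|_{o}$. By naturality, $\|D\phi(\alpha)\|_{o}=\|\alpha\|_{\phi^{-1}o}$.

The space $H_{Y}^{+}$ is the graph of the \emph{period operator} $Z(Y):H_{o}^{+}\to H_{o}^{-}$. It depends holomorphically on $Y$, and $Z(o)=0$. Define $T_{Y}$ by $\|\alpha\|_{Y}^{2}=\langle T_{Y}\alpha,\alpha\rangle_{o}$, and let
\[
R_{Y}\eqdf\begin{pmatrix}0&Z(Y)^{*}\\ Z(Y)&0\end{pmatrix}.
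\]
Since $1+R_{Y}$ maps $H_{o}^{\pm}$ onto $H_{Y}^{\pm}$, we have
\begin{equation}\label{eq:cayley}
T_{Y}=(1-R_{Y})(1+R_{Y})^{-1},\qquad\text{and hence}\qquad1-\|Z(Y)\|\geq e^{-2d_{\T}(o,Y)}.
\end{equation}
Put
\[
P(Y)\eqdf-\tfrac{1}{2}\tau\log(1-Z(Y)^{*}Z(Y)),
\]
and let $P(Y,Y')$ be the same quantity for $Y'$ with base point $Y$. The identity map $(H,\|\cdot\|_{Y})\to(H,\|\cdot\|_{Y'})$ has singular values in pairs $e^{\pm r}$ with $r\geq0$, and $P(Y,Y')=\tau(\log\cosh r)$. Hence $P$ is symmetric, and it is within $(g-1)\log2$ of
\[
P^{+}(Y,Y')\eqdf\tau\log^{+}\left|\mathrm{id}:(H,\|\cdot\|_{Y})\to(H,\|\cdot\|_{Y'})\right|
\]
when $V=\ell^{2}\Gamma$ or $x$ is irreducible. The function $P^{+}$ satisfies the triangle inequality. For $V=\ell^{2}\Gamma$ both functions are $\MCG$-invariant.

A \emph{Lagrangian} is a subspace $U\subset H$ equal to its $q$-orthogonal. Equivalently, it is the graph of a unitary $W:H_{o}^{+}\to H_{o}^{-}$. The complexification of a Lagrangian subspace of $T_{x}\M$ is an example.

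\begin{lem}\label{lem:formulas}
For $Y,Y'\in\T$,
\begin{equation}\label{eq:three}
P(Y,Y')=P(Y)+P(Y')+\tau\log|1-Z(Y)^{*}Z(Y')|.
\end{equation}
If $U$ is the graph of a unitary $W$, then
\begin{equation}\label{eq:jac}
\tau\log\left|\mathrm{id}:(U,\|\cdot\|_{o})\to(U,\|\cdot\|_{Y})\right|=P(Y)+\tau\log|W-Z(Y)|.
\end{equation}
\end{lem}

\begin{proof}
Write $Z=Z(Y)$ and $Z'=Z(Y')$. The $q$-orthogonal projection $H_{Y'}^{+}\to H_{Y}^{+}$ has singular values $\cosh r$. In orthonormal frames it is
\[
(1-Z^{*}Z)^{-1/2}(1-Z^{*}Z')(1-Z'^{*}Z')^{-1/2}.
\]
Since $\tau\log|\cdot|$ is additive on products of invertible operators, (\ref{eq:three}) follows.

For $u=(\alpha,W\alpha)$ the component in $H_{Y}^{-}$ is $u^{-}=(Z^{*}\beta,\beta)$, where $\beta=(1-ZZ^{*})^{-1}(W-Z)\alpha$. As $q(u)=0$,
\[
\|u\|_{Y}^{2}=-2q(u^{-})=2\|(1-ZZ^{*})^{-1/2}(W-Z)\alpha\|_{o}^{2}.
\]
Since $\|u\|_{o}^{2}=2\|\alpha\|_{o}^{2}$, this gives (\ref{eq:jac}).
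\end{proof}

\subsection{The curve complex and Kleinian groups}\label{ss:curve}

The curve complex $\CC$ is Gromov hyperbolic \cite{MM}, and $\partial\CC$ is the space of ending laminations \cite{Kla}. We map $\T$ to $\CC$ by taking a shortest curve. Convergence $Y\to\xi\in\partial\CC$, the distance $d_{\CC}$, and the Gromov product $(Y|Y')$ based at $o$ all refer to these images. Put
\[
Y_{k}\eqdf\phi_{k}^{-1}o=s_{1}^{-1}\cdots s_{k}^{-1}o.
\]
We use the following facts.
\begin{description}
\item[(F1)] Almost surely $Y_{k}$ converges to a point $\xi_{\infty}\in\partial\CC$, whose law has no atoms \cite{MT}.
\item[(F2)] In any Teichm\"uller disc centered at $o$, almost every ray converges to a point of $\partial\CC$ \cite{KMS,Kla}.
\item[(F3)] If $Y\to\xi\in\partial\CC$, then the corresponding points of a Bers slice converge to a Kleinian group that depends only on $\xi$. Its domain of discontinuity is connected, and its limit set has area zero.
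\end{description}
For (F3), any accumulation point in the compact closure of the slice has ending lamination $\xi$ by \cite[Thm.~1.1]{BBCM}. It is then unique by the ending lamination theorem \cite{BCM}, and the statement on area is due to Thurston and Bonahon \cite{Bon}.

We also need two consequences of hyperbolicity.
\begin{description}
\item[(F4)] For every $\zeta\in\partial\CC$ there are $\psi_{m}\in\MCG$ with $\psi_{m}\xi_{\infty}\to\zeta$ in probability.
\item[(F5)] If $(\phi o|\phi^{-1}o)\leq r$ and $d_{\CC}(o,\phi o)\geq2r+C$, then $\phi$ is pseudo-Anosov, and $(\phi^{-m}o|\phi^{-1}o)\geq d_{\CC}(o,\phi o)-r-C$ for all $m\geq1$.
\end{description}
Fact (F5) is the local-to-global principle for the chain $(\phi^{m}o)_{m}$. For (F4), choose $\psi_{m}o\to\zeta$ and use
\[
(\psi_{m}\xi_{\infty}|\psi_{m}o)\geq d_{\CC}(o,\psi_{m}o)-(\xi_{\infty}|\psi_{m}^{-1}o)-C.
\]
The subtracted Gromov product is tight. Indeed, if $\xi'_{\infty}$ is an independent copy of $\xi_{\infty}$, then for every $Y$ we have $\PP((\xi_{\infty}|Y)>r)^{2}\leq\PP((\xi_{\infty}|\xi'_{\infty})>r-C)$, and this tends to $0$ as $r\to\infty$ by (F1).

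\section{Period operators at large $n$}\label{sec:period}

\subsection{Statement of main sectional results}

In this section $Z$ and $P$ without a subscript refer to $\ell^{2}\Gamma$.

\begin{prop}\label{prop:approx}
Let $x_{i}:\Gamma\to\SU(n_{i})$ with $n_{i}\to\infty$ and $\reg(x_{i})\to0$. Then for all $Y,Y'\in\T$,
\[
P_{x_{i}}(Y)\to P(Y),\qquad\|Z_{x_{i}}(Y)-Z_{x_{i}}(Y')\|_{2}\to\|Z(Y)-Z(Y')\|_{2}.
\]
\end{prop}

By (\ref{eq:reg}), the same limits hold in probability when $x$ has law $\nu$. The quantities are bounded, so they also hold in mean.

\begin{prop}\label{prop:cont}
For each $\xi\in\partial\CC$ there is a unitary $Z(\xi):H_{o}^{+}\to H_{o}^{-}$ such that $\|Z(Y)-Z(\xi)\|_{2}\to0$ as $Y\to\xi$ in $\T\cup\partial\CC$.
\end{prop}

\begin{prop}\label{prop:torsion}
If $\phi$ is pseudo-Anosov, then $\displaystyle\lim_{m\to\infty}\frac{P(o,\phi^{m}o)}{m}=\frac{\Vol(X_{\phi})}{6\pi}$.
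\end{prop}

\subsection{Proof of Proposition \ref{prop:approx}}\label{ss:approx}

Let $V_{i}$ be the complexified adjoint representation of $x_{i}$. Its normalized character tends to the regular character. The standard cell structure of $\Sigma_{g}$ gives the complex
\[
V\xrightarrow{\partial_{0}}V^{2g}\xrightarrow{\partial_{1}}V,
\]
whose differentials are matrices over $\Z[\Gamma]$.

Consider a uniformly bounded family of operators $A_{V}$ on $V^{2g}$, where $V$ runs over the $V_{i}$ and $\ell^{2}\Gamma$. Call it \emph{approximable} if for every $\epsilon>0$ there is a matrix $a$ over $\C[\Gamma]$ with
\[
\limsup_{i}\|A_{V_{i}}-a\|_{2}<\epsilon,\qquad\|A_{\ell^{2}\Gamma}-a\|_{2}<\epsilon.
\]
Approximable families form a $*$-algebra that is closed under continuous functional calculus of self-adjoint elements. For each of them $\tau(A_{V_{i}})\to\tau(A_{\ell^{2}\Gamma})$.

For $V=\ell^{2}\Gamma$, the operators $\partial_{0}$ and $\partial_{1}^{*}$ are bounded below, by non-amenability and Poincar\'e duality. Fix a continuous $\chi:[0,\infty)\to[0,1]$ with $\chi(0)=0$ that equals $1$ on the non-zero spectra of $\partial_{0}\partial_{0}^{*}$ and $\partial_{1}^{*}\partial_{1}$ in this representation. In $V_{i}$, the operator $\chi(\partial_{0}\partial_{0}^{*})$ is dominated by the projection onto $\mathrm{im}\,\partial_{0}$. The trace of the former tends to $1$, and that of the latter is at most $1$. So this projection is approximable. The same holds for $\mathrm{im}\,\partial_{1}^{*}$, and therefore for the projection $\Pi$ onto $\ker\partial_{0}^{*}\cap\ker\partial_{1}\cong H$.

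Let $j$ be a local map from cochains to forms that induces the identity in cohomology, for example the Whitney map of a subdivision. The Hodge norm is given on the range of $\Pi$ by
\[
Q_{Y}=\Pi j^{*}\mathbf{1}_{\{0\}}(\Delta)j\Pi,
\]
where $\Delta$ is the Laplacian on $V$-valued $1$-forms on the hyperbolic surface $Y$. The operator $Q_{Y}$ is bounded above and below on the range of $\Pi$, uniformly in $V$, because the periods of a harmonic form are bounded by its $L^{2}$ norm.

By Gaussian decay of the heat kernel, $j^{*}e^{-s\Delta}j$ is a matrix over $\ell^{1}(\Gamma)$. The non-zero spectrum of $\Delta$ consists of two copies of that of the Laplacian $\Delta_{0}$ on sections. So replacing $\mathbf{1}_{\{0\}}(\Delta)$ by $e^{-s\Delta}$ changes $Q_{Y}$ by a bounded positive operator of trace $O_{Y}(\tau(e^{-s\Delta_{0}}))$. As $i\to\infty$, $\tau(e^{-s\Delta_{0}})$ tends to the area of $Y$ times the diagonal value of the heat kernel of the hyperbolic plane. This tends to $0$ as $s\to\infty$. Hence $Q_{Y}$ is approximable.

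By (\ref{eq:cayley}), $R_{Y}=(Q_{o}+Q_{Y})^{-1}(Q_{o}-Q_{Y})$ on the range of $\Pi$. So the trace of any polynomial in $R_{Y}$ and $R_{Y'}$ converges. The proposition follows from
\[
P(Y)=-\tfrac{1}{4}\tau\log(1-R_{Y}^{2}),\qquad\|Z(Y)-Z(Y')\|_{2}^{2}=\tfrac{1}{2}\tau\left((R_{Y}-R_{Y'})^{2}\right),
\]
since (\ref{eq:cayley}) keeps the spectrum of $R_{Y}$ away from $\pm1$. \qed

\subsection{Proof of Proposition \ref{prop:cont}}

Write $o=\Gamma\backslash\mathbb{D}$, where $\mathbb{D}$ is the unit disc. Represent $Y$ by a $\Gamma$-invariant Beltrami coefficient on $\mathbb{D}$, extended by zero. Let $f_{Y}$ be the corresponding quasiconformal map of the plane, with $f_{Y}(z)=z+O(1/z)$ at infinity. It is conformal on the exterior $\mathbb{D}^{*}$ of the disc. Its Grunsky coefficients are defined by
\[
\log\frac{f_{Y}(z)-f_{Y}(w)}{z-w}=-\sum_{l,m\geq1}b_{lm}z^{-l}w^{-m},
\]
and its Faber polynomials satisfy $F_{m}(f_{Y}(z))=z^{m}+m\sum_{l}b_{lm}z^{-l}$ on $\mathbb{D}^{*}$ \cite[Ch.~4]{Duren}.

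The function $F_{m}\circ f_{Y}$ is continuous on the closed disc. It has finite energy and is holomorphic for the complex structure $Y$. So its differential represents an element of $H_{Y}^{+}$. The $o$-harmonic representative has the same boundary values, and so is the differential of
\[
z^{m}+m\sum_{l}b_{lm}\bar{z}^{\,l}.
\]
Up to a common constant, the differentials of $z^{m}/\sqrt{m}$ and $\bar{z}^{\,l}/\sqrt{l}$ are orthonormal bases of $H_{o}^{+}$ and $H_{o}^{-}$. In these bases $Z(Y)$ is therefore the Grunsky matrix $(\sqrt{lm}\,b_{lm})$.

Let $Y\to\xi$ with $Y\in\T$. By (F3), $f_{Y}$ converges locally uniformly on $\mathbb{D}^{*}$ to a univalent function $f_{\xi}$, and the complement of $f_{\xi}(\mathbb{D}^{*})$ has area zero. The Grunsky matrix of such a function is unitary \cite[Ch.~4]{Duren}. Call it $Z(\xi)$. The contractions $Z(Y)$ converge to $Z(\xi)$ entrywise, hence weakly, so $Z(\xi)$ is $\Gamma$-equivariant. The convergence is strong, since
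\[
\|(Z(Y)-Z(\xi))\alpha\|^{2}\leq2\|\alpha\|^{2}-2\,\mathrm{Re}\langle Z(Y)\alpha,Z(\xi)\alpha\rangle\to0.
\]
As $\tau$ is finite and normal, we obtain convergence in $\|\cdot\|_{2}$. Convergence along sequences in $\partial\CC$ follows by a diagonal argument. \qed

\subsection{Proof of Proposition \ref{prop:torsion}}

Let $G=\pi_{1}(X_{\phi})=\Gamma\rtimes\langle t\rangle$, and let $\tau$ now denote the $G$-trace. The $L^{2}$ cochain complex of $X_{\phi}$ is, up to a shift, the mapping cone of $1-f$ on $C^{*}=C^{*}(\Sigma_{g},\ell^{2}G)$. Here $f$ is the chain map given by $\phi$ and translation by $t$. Let $A$ be the map induced by $f$ on $H^{1}(\Gamma,\ell^{2}G)$.

The subcomplex $C^{0}\to\mathrm{im}\,\partial_{0}$ and the quotient complex $C^{1}/\ker\partial_{1}\to C^{2}$ are contractible and preserved by $f$. Each occurs twice in the cone, in degrees that differ by one. Their contributions cancel in the sum formula for $L^{2}$-torsion \cite[\S3.3]{Luck}. So the $L^{2}$-torsion of $X_{\phi}$ is $\pm\tau\log|1-A|$. By \cite{LS} it equals $-\Vol(X_{\phi})/6\pi$.

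Let $\beta$ be the Brown measure of $A$. The automorphisms $t\mapsto e^{i\theta}t$ preserve the trace and multiply $A$ by unit scalars, so $\beta$ is rotation invariant. Therefore
\[
\tau\log|1-A|=\int\log|1-z|\,d\beta(z)=\int\log^{+}|z|\,d\beta(z).
\]
This is non-negative, so it equals $\Vol(X_{\phi})/6\pi$.

By Haagerup and Schultz \cite[Thm.~8.1]{HS}, $|A^{m}|^{1/m}$ converges strongly to an operator whose distribution is that of $|z|$ under $\beta$. So the last integral is $\lim_{m}\frac{1}{m}\tau\log^{+}|A^{m}|$. Finally, use the Hodge norm at $o$. Naturality of Hodge norms and induction from $\Gamma$ to $G$ give $\tau\log^{+}|A^{m}|=P^{+}(o,\phi^{m}o)$. \qed

\section{Absence of zero exponents}\label{sec:hyp}

\subsection{Statement of main sectional result and setup}

Let $\Omega$ be the space of sequences $\mathbf{s}=(s_{j})_{j\in\Z}$, with shift $\sigma$. The map
\[
F(\mathbf{s},x)\eqdf(\sigma\mathbf{s},s_{1}x)
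\]
preserves $\mu^{\Z}\times\nu$, and is ergodic because $\MCG$ is ergodic on $\M$. The derivative cocycle is bounded, by (\ref{eq:qc}).

\begin{prop}\label{prop:hyp}
No Lyapunov exponent of the derivative cocycle is zero.
\end{prop}

Consequently $T_{x}\M=E^{u}\oplus E^{s}$ almost everywhere, and both summands are Lagrangian. The unstable space $E^{u}$ depends only on $x$ and $(s_{j})_{j\leq0}$. The stable space $E^{s}$ depends only on $x$ and $(s_{j})_{j\geq1}$.

We use a criterion of Bader and Furman \cite[Thm.~5.3 and Ex.~5.1]{BF}; see also \cite{BF2}. Consider a cocycle over an ergodic probability preserving action of a countable group, with values in a connected, non-compact, center-free simple Lie group. If it is not cohomologous to a cocycle into a proper algebraic subgroup, then its Lyapunov spectrum along a generating random walk is simple, provided it is integrable. For $\mathrm{Sp}(2d,\R)$ modulo its center, simplicity excludes zero exponents.

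Suppose, then, that the derivative cocycle is cohomologous into an algebraic subgroup of $\mathrm{Sp}(2d,\R)$. By Chevalley's theorem this subgroup is the stabilizer of a point in the projective space of some representation. We obtain a measurable $\MCG$-equivariant section $p$ of the associated projective bundle. Let $\fh_{x}\subset\mathfrak{sp}(T_{x}\M)$ be the Lie algebra of the stabilizer of $p(x)$. \emph{We must show that $\fh_{x}=\mathfrak{sp}(T_{x}\M)$ for almost every $x$.} We identify $\mathfrak{sp}(T_{x}\M)$ with $\Sym^{2}T_{x}\M$, so that $[u^{2},w^{2}]$ is a fixed non-zero multiple of $\omega(u,w)uw$.

\subsection{Generic representations}

Use the presentation
\[
\Gamma=\langle c_{1},\ldots,c_{2g}\mid c_{1}c_{2}\cdots c_{2g}=c_{2g}\cdots c_{2}c_{1}\rangle,
\]
in which the $c_{i}$ are simple loops and any two cross once, at the base point. For $a\in\Gamma$ let $\ft_{a}\subset\mathfrak{su}(n)$ be the centralizer of $x(a)$.

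\begin{lem}\label{lem:generic}
Let $a,b,b'$ be three distinct generators. For almost every $x$ the following hold.
\begin{enumerate}
\item Each of $x(a),x(b),x(b')$ generates a dense subgroup of a maximal torus. In an eigenbasis of $x(a)$, the matrix $B=x(b)$ has no zero entry, and $B_{pq}B_{qr}B_{rp}\neq B_{pr}B_{rq}B_{qp}$ for distinct $p,q,r$.
\item The inner product $\ft_{a}\times\ft_{b}\to\R$ has distinct non-zero singular values, and so does $\ft_{a}\times\ft_{b'}\to\R$. The resulting singular bases $(e_{i})$ and $(e'_{j})$ of $\ft_{a}$ satisfy $\langle e_{i},e'_{j}\rangle\neq0$ for all $i,j$.
\item The sum $\ft_{a}+\ft_{b}+\ft_{b'}$ is direct.
\end{enumerate}
\end{lem}

\begin{proof}
After symmetrizing and clearing discriminants, the conditions say that countably many polynomials in the entries of $x$ and their conjugates do not vanish. By \S\S\ref{ss:abg}, it is enough to satisfy each condition at one point of $\Hom(\Gamma,\SU(n))$.

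Any three \emph{symmetric} elements of $\SU(n)$ can be prescribed as $x(a),x(b),x(b')$. To see this, leave one further generator $c$ unknown and send the others to $1$. The relation reads $A_{1}x(c)A_{2}=A_{2}^{T}x(c)A_{1}^{T}$. It asks that $x(c)$ conjugate a unitary matrix to its transpose, which is possible. If $g\geq3$, any three elements can be prescribed. This is because the complement of the three loops is connected and contains a handle, and every element of $\SU(n)$ is a commutator. For the same reason $x(a),x(b)$ can be arbitrary for all $g\geq2$. This gives (1).

Now let $x(a)$ be diagonal, and let $x(b),x(b')$ have eigenbases $e^{sA},e^{sA'}$. Here $s$ is small, $A,A'$ are skew-Hermitian with zero diagonal, and all three matrices have distinct eigenvalues. If $A,A'$ are real, the three matrices are symmetric.

The pairing of $\ft_{a}$ with $\ft_{b}$ has matrix
\[
\left(|(e^{sA})_{pq}|^{2}\right)_{p,q}=1-s^{2}L_{A}+O(s^{3})
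\]
on vectors with sum zero, where $L_{A}$ is the graph Laplacian with weights $|A_{pq}|^{2}$. The Laplacians with positive weights form an open set of symmetric operators on these vectors. Generic real $A,A'$ therefore give (2).

If (3) failed for arbitrarily small $s$, we would obtain $[A,u]+[A',u']=0$ for some traceless diagonal $u,u'$, not both zero. For $n\geq4$, take $A,A'$ real with supports two edge-disjoint spanning trees of the complete graph. For $g\geq3$, take $A$ real and $A'$ imaginary, with all off-diagonal entries non-zero. Either choice forces $u=u'=0$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:hyp}}

We recall some results of Goldman \cite{Gol86}. Let $a$ be a non-separating simple closed curve. On the open set where $x(a)$ has distinct eigenvalues, the vector $\theta_{a}(x)$ of its eigenangles is the moment map of an action of the maximal torus $\mathbb{T}$. The Dehn twist about $a$ acts, with a suitable sign, by
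\[
t_{a}x=\exp(\theta_{a}(x))\cdot x.
\]
Let $V_{a}\subset T_{x}\M$ be the image of $\ft_{a}$ under the infinitesimal action. It is isotropic. If $a$ and $b$ cross once, then $\omega:V_{a}\times V_{b}\to\R$ is the inner product of $\ft_{a}$ and $\ft_{b}$, up to a non-zero constant. In particular $\ft_{a}\cong V_{a}$ almost everywhere.

Differentiating the twist gives
\[
Dt_{a}^{m}=D(\exp(m\theta_{a}(x)))\circ(1+m\fn_{a}),
\]
where the first factor is the derivative of a fixed element of $\mathbb{T}$. The square-zero operator $\fn_{a}$ is a non-zero multiple of $\sum_{i}e_{i}^{2}$, for any orthonormal basis $(e_{i})$ of $\ft_{a}\cong V_{a}$. All statements below hold for almost every $x$.

\emph{Claim A: $\fn_{a}\in\fh_{x}$.} The map $(x,z)\mapsto(t_{a}x,z\exp\theta_{a}(x))$ preserves the product measure on $\M\times\mathbb{T}$. By Lusin's theorem and Poincar\'e recurrence, there are $m_{i}\to\infty$ with $\exp(m_{i}\theta_{a}(x))\to1$ and $p(t_{a}^{m_{i}}x)\to p(x)$. Hence $(1+m_{i}\fn_{a})p(x)\to p(x)$. An orbit of a one-parameter unipotent group in projective space converges to a fixed point of that group. So $p(x)$ is fixed, proving the claim.

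Call a subspace $E$ \emph{full} if $\Sym^{2}E\subset\fh_{x}$. If $E,E'$ are full and $\omega(E,E')\neq0$, then $E+E'$ is full. Indeed, the products $uw$ with $u\in E$, $w\in E'$ and $\omega(u,w)\neq0$ lie in $\fh_{x}$, and they span $E\cdot E'$.

\emph{Claim B: every $V_{a}$ is full.} Since $\nu$ is $\MCG$-invariant, we may take $a,b,b'$ as in Lemma \ref{lem:generic}. Let $e_{i}\in V_{a}$ and $f_{i}\in V_{b}$ be the singular bases, with singular values $\lambda_{i}$. Then $[\fn_{a},\fn_{b}]$ is a non-zero multiple of $\sum_{i}\lambda_{i}e_{i}f_{i}$. Bracketing $\fn_{a}$ with it $m$ times shows that $\sum_{i}\lambda_{i}^{2m}e_{i}^{2}\in\fh_{x}$. The $\lambda_{i}$ are distinct, so each line $\R e_{i}$ is full. In the same way, the singular vectors $f'_{j}\in V_{b'}$ span full lines. By part (2) of the lemma, $\omega(e_{i},f'_{1})\neq0$ for all $i$. Hence $V_{a}+\R f'_{1}$ is full, proving the claim.

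Let $E$ be the sum of the $V_{a}$ over the curves $a=c_{i}^{m}c_{j}$, for $i\neq j$ and $m\in\Z$. These curves are simple and non-separating. The curve $c_{i}^{m}c_{j}$ crosses $c_{i}$ once, and the $c_{i}$ cross each other once. So $E$ is full, and it remains to prove the following.

\emph{Claim C: $E=T_{x}\M$.} Let $u$ be $\omega$-orthogonal to $E$. Then $u$ is a first order deformation of $x$ along which the eigenvalues of every $x(c_{i}^{m}c_{j})$ are stationary.

Fix $i\neq j$. After conjugating, we may assume that $x(c_{i})$ is diagonal and stationary. Put $B=x(c_{j})$. By part (1) of the lemma, the characteristic polynomial of $zB$ is stationary for all $z\in\mathbb{T}$. So all principal minors of $B$ are stationary. In particular, so are
\[
B_{pp},\qquad B_{pq}B_{qp},\qquad B_{pq}B_{qr}B_{rp}+B_{pr}B_{rq}B_{qp}.
\]
The two cubic terms are distinct and have stationary sum and product, so each is stationary. The logarithmic derivatives $y_{pq}$ of the entries $B_{pq}$ thus satisfy $y_{pq}+y_{qr}+y_{rp}=0$ for all $p,q,r$. This means $y_{pq}=y_{p}-y_{q}$, so $B$ moves by diagonal conjugation.

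Therefore the cocycle $u$ agrees on $\langle c_{i},c_{j}\rangle$ with the coboundary of some $w_{ij}=w_{ji}\in\mathfrak{su}(n)$. For distinct $i,j,l$, the elements
\[
w_{ij}-w_{il}\in\ft_{c_{i}},\qquad w_{jl}-w_{ij}\in\ft_{c_{j}},\qquad w_{il}-w_{jl}\in\ft_{c_{l}}
\]
have sum zero. By part (3) they vanish. So all $w_{ij}$ are equal, and $u=0$ in cohomology. \qed

\section{The sum of the exponents at large $n$}\label{sec:sum}

\subsection{Statement of main sectional result}

If the Lagrangian $U$ is the graph of $W$, define
\[
N(U,Y,t)\eqdf\tau\,\mathbf{1}_{[0,t]}(|W-Z(Y)|).
\]
This measures the part of $U$ that is close to $H_{Y}^{+}$. A \emph{field of rank $n$} is a random pair $(x,U)$, independent of $s_{1},s_{2},\ldots$, where $x$ has law $\nu$ and $U$ is a Lagrangian in $T_{x}\M\otimes\C$. Let
\[
a(t,k)\eqdf\limsup_{n\to\infty}\ \sup_{\text{fields of rank }n}\E[N(U,Y_{k},t)].
\]
Similarly, let $a_{\infty}(t,k)$ be the supremum of $\E[N(U,Y_{k},t)]$ over the Lagrangians $U\subset H^{1}(\Gamma,\ell^{2}\Gamma)$.

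\begin{thm}\label{thm:trans}
We have $\lim_{t\to0}\limsup_{k\to\infty}a(t,k)=0$. The same holds for $a_{\infty}$.
\end{thm}

\subsection{Proof of Theorem \ref{thm:trans}}\label{ss:trans}

Fix a Teichm\"uller disc centered at $o$. Let $Y(\theta,R)$ be its point at distance $R$ from $o$ in the direction $\theta\in\R/\Z$.

\begin{lem}\label{lem:N}
Let $V=\ell^{2}\Gamma$, or let $x$ be irreducible. For any Lagrangian $U$, any $\psi\in\MCG$ and $0<t<1$,
\begin{align}
N(U,Y,t)&\leq N(U,Y',2t)+t^{-2}\|Z(Y)-Z(Y')\|_{2}^{2},\label{eq:N1}\\
N(U,\psi Y,t)&\leq N(\psi^{-1}U,Y,C_{\psi}t),\label{eq:N2}\\
\int_{0}^{1}N(U,Y(\theta,R),t)\,d\theta&\leq\frac{(g-1)\log2}{\log(1/t)}.\label{eq:N3}
\end{align}
The constant $C_{\psi}$ does not depend on $V$.
\end{lem}

\begin{proof}
The first bound combines Weyl's inequality for singular values with Chebyshev's inequality.

For $u=(\alpha,W\alpha)$, the $o$-distance from $u$ to $H_{Y}^{+}$ lies between $\|(W-Z(Y))\alpha\|_{o}/\sqrt{2}$ and $\|(W-Z(Y))\alpha\|_{o}$. So, up to a bounded factor in $t$, $N(U,Y,t)$ is the largest $\tau$-dimension of a subspace of $U$ on which this distance is at most $t\|u\|_{o}$. The map induced by $\psi^{-1}$ sends $H_{\psi Y}^{+}$ to $H_{Y}^{+}$, and by (\ref{eq:qc}) it distorts $\|\cdot\|_{o}$ by a bounded factor. This gives (\ref{eq:N2}).

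Finally, $\tau\log|W-Z(Y)|=\mathrm{Re}\,\tau\log(1-W^{*}Z(Y))$ is harmonic on the disc and vanishes at $o$. It is at most $(g-1)\log2-N(U,Y,t)\log(1/t)$. The mean value property gives (\ref{eq:N3}).
\end{proof}

We treat $a$. The proof for $a_{\infty}$ is the same, with the limits in $n$ omitted. The function $A(t)\eqdf\limsup_{k}a(t,k)$ is non-decreasing. Suppose for contradiction that $A\eqdf\lim_{t\to0}A(t)>0$.

\emph{Step 1: no field is close to all translates of the walk.} Choose $t_{0}<\frac{1}{2}$ such that the right hand side of (\ref{eq:N3}) at $2t_{0}$ is less than $A/4$. By (F2), $Y(\theta,R)\to\zeta(\theta)\in\partial\CC$ as $R\to\infty$, for almost every $\theta$. By (F4) and Proposition \ref{prop:cont}, $Z(\zeta(\theta))$ is a limit in mean square of operators $Z(\psi\xi_{\infty})$ with $\psi\in\MCG$. All these operators are contractions. So there are $R$, a finite set $S\subset\MCG$, and a measurable map $\theta\mapsto\psi_{\theta}\in S$ such that
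\[
\int_{0}^{1}\E\|Z(\psi_{\theta}\xi_{\infty})-Z(Y(\theta,R))\|_{2}^{2}\,d\theta<\frac{At_{0}^{2}}{4}.
\]
Choose $c>0$ and integers $m(\psi)$ such that $\mu^{*m(\psi)}(\psi)\geq c$ for all $\psi\in S$.

By (F1) and Proposition \ref{prop:cont}, for all large $k$ the last display remains true with $Y_{k-m(\psi_{\theta})}$ in place of $\xi_{\infty}$. By Proposition \ref{prop:approx}, for each such $k$ and all large $n$ it remains true with $Z_{x}$ in place of $Z$, after averaging over $x$. Then (\ref{eq:N1}) and (\ref{eq:N3}) show that every field of rank $n$ satisfies
\begin{equation}\label{eq:step1}
\int_{0}^{1}\E[N(U,\psi_{\theta}Y_{k-m(\psi_{\theta})},t_{0})]\,d\theta\leq\frac{A}{2}.
\end{equation}

\emph{Step 2: a nearly extremal field is close to all of them.} Let $\delta=cA/8$. Let $C_{1}$ be the largest of the constants $C_{\psi'}$, where $\psi'$ lies in the support of some $\mu^{*m(\psi)}$ with $\psi\in S$. Choose $t<t_{0}$ with $A(C_{1}t)<A+\delta$. There are arbitrarily large $k$ such that
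\[
a(t,k)>A-\delta,\qquad a(C_{1}t,k-m(\psi))<A+\delta\quad\text{for all }\psi\in S.
\]
Fix such a $k$, large enough for Step 1. For arbitrarily large $n$ there is a field of rank $n$ with $\E[N(U,Y_{k},t)]>A-\delta$.

Let $\psi\in S$ and $m=m(\psi)$. Since $\mu$ is symmetric,
\[
\E[N(U,Y_{k},t)]=\sum_{\psi'}\mu^{*m}(\psi')\,\E[N(U,\psi'Y_{k-m},t)].
\]
The image of a field under $\psi'^{-1}$ is a field, because $\nu$ is invariant. So by (\ref{eq:N2}), each expectation on the right is less than $A+\delta$ when $n$ is large. Their weighted average exceeds $A-\delta$, and $\psi$ has weight at least $c$. Hence
\[
\E[N(U,\psi Y_{k-m(\psi)},t)]\geq A-\frac{2\delta}{c}=\frac{3A}{4}\qquad\text{for every }\psi\in S.
\]
As $t<t_{0}$, this contradicts (\ref{eq:step1}). \qed

\subsection{Proof of Theorem \ref{thm:lyap}}\label{ss:lyap}

By Kingman's theorem applied to $P^{+}$, the ratio $P(Y_{k})/k$ converges almost surely and in mean to a constant $p$. We show first that $\Lambda_{n}/D\to p$, and then that $p=v/6\pi$.

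By Proposition \ref{prop:hyp}, $(x,E^{u}\otimes\C)$ is a field of rank $n$. Let $W$ be its unitary. By the ergodic theorem, $k\Lambda_{n}$ is the expected logarithm of the Jacobian of $D\phi_{k}$ on $E^{u}$. So (\ref{eq:jac}) gives
\[
\frac{k\Lambda_{n}}{D}=\E[P_{x}(Y_{k})]+\E\left[\tau\log|W-Z_{x}(Y_{k})|\right].
\]
By (\ref{eq:cayley}), the singular values of $W-Z_{x}(Y_{k})$ lie in $[e^{-Ck},2]$. Splitting them at $t<\frac{1}{2}$ and using Proposition \ref{prop:approx}, we obtain
\[
\limsup_{n\to\infty}\left|\frac{\Lambda_{n}}{D}-\frac{\E[P(Y_{k})]}{k}\right|\leq\frac{(g-1)\log(1/t)}{k}+Ca(t,k).
\]
Let $k\to\infty$ and then $t\to0$. Theorem \ref{thm:trans} gives $\Lambda_{n}/D\to p$.

We now identify $p$. Write $\phi=\phi_{k}$. Proposition \ref{prop:torsion} and the triangle inequality for $P^{+}$ give
\[
\frac{\Vol(X_{\phi})}{6\pi}\leq P(Y_{k})+C
\]
whenever $\phi$ is pseudo-Anosov. Hence $v/6\pi\leq p$.

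For the reverse inequality, apply (\ref{eq:three}) to $\phi^{-m}o$ and $\phi o$:
\[
P(o,\phi^{m+1}o)=P(o,\phi^{m}o)+P(Y_{k})+\tau\log|K_{m}|,\qquad K_{m}\eqdf1-Z(\phi^{-m}o)^{*}Z(\phi o).
\]
We have $|K_{m}|\geq1-\|Z(\phi o)\|\geq e^{-Ck}$. Summing over $m$ and using Proposition \ref{prop:torsion},
\begin{equation}\label{eq:vol-lower}
\frac{\Vol(X_{\phi})}{6\pi}\geq P(Y_{k})-(g-1)\log(1/t)-Ck\sup_{m\geq1}\tau\,\mathbf{1}_{[0,t]}(|K_{m}|).
\end{equation}

Take two independent copies of the walk, with limits $\xi$ and $\xi'$. We may build $\phi_{k}$ so that the first half of the word $\phi_{k}^{-1}$ comes from the first copy, and the first half of the word $\phi_{k}$ comes from the second. By (F1), $(Y_{k}|Y_{\lfloor k/2\rfloor})\to\infty$ in probability. So in this coupling $\phi_{k}^{-1}o\to\xi$ and $\phi_{k}o\to\xi'$ in probability. Since $\xi\neq\xi'$ almost surely, (F5) shows that $\phi_{k}^{-m}o\to\xi$ uniformly in $m\geq1$. By Proposition \ref{prop:cont},
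\[
\sup_{m\geq1}\|K_{m}-Z(\xi)^{*}(Z(\xi)-Z(\xi'))\|_{2}\to0\quad\text{in probability.}
\]

Apply the statement about $a_{\infty}$ in Theorem \ref{thm:trans} to the graph of $Z(\xi)$ and the second copy of the walk. Together with (\ref{eq:N1}), it shows that $Z(\xi)-Z(\xi')$ is almost surely injective. By Weyl's inequality as in (\ref{eq:N1}), the supremum in (\ref{eq:vol-lower}) then tends to $0$ in probability, as $k\to\infty$ and then $t\to0$. Hence $v/6\pi\geq p$. \qed

\section{Producing fixed points}\label{sec:horse}

\subsection{Statement of main sectional result}

\begin{thm}\label{thm:horse}
Fix $n$ and $\epsilon>0$. Then a.a.s.\ there is a set $\mathcal{X}\subset\M$ of at least $e^{(\Lambda_{n}-\epsilon)k}$ hyperbolic fixed points of $\phi_{k}$ that are pairwise $\epsilon$-distinct and $(\epsilon+\int\reg\,d\nu)$-regular. Moreover, the full shift on $\mathcal{X}$ is a factor of the restriction of $\phi_{k}$ to a compact invariant subset of $\M$.
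\end{thm}

\subsection{Lyapunov charts}

Choose $\lambda>0$ such that all exponents have modulus greater than $3\lambda$. Let $\kappa>0$ be small in terms of $\lambda$, $\epsilon$ and $n$. On $\R^{d}\times\R^{d}$ we use the maximum of the two Euclidean norms. For almost every $z=(\mathbf{s},x)$ there are a number $\ell(z)\geq1$ and a chart $\Psi_{z}$, both measurable in $z$, with the following properties on the box of radius $\ell(z)^{-1}$ about $0$.
\begin{description}
\item[(C1)] $e^{-\kappa}\leq\ell(Fz)/\ell(z)\leq e^{\kappa}$.
\item[(C2)] $\Psi_{z}(0)=x$, and $D\Psi_{z}(0)$ maps the two factors to $E^{u}$ and $E^{s}$. The chart is $\ell(z)$-bi-Lipschitz for $\dist$, and its second derivative is bounded by $\ell(z)$. The image of the box contains the ball of radius $\ell(z)^{-2}$ about $x$.
\item[(C3)] $\Psi_{Fz}^{-1}s_{1}\Psi_{z}(u,w)=(A_{z}u,B_{z}w)+e_{z}(u,w)$, where $\|A_{z}^{-1}\|,\|B_{z}\|\leq e^{-2\lambda}$. The map $e_{z}$ and its derivative vanish at $0$, and $\mathrm{Lip}(De_{z})\leq\kappa\ell(z)$.
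\end{description}
This is the usual construction \cite{BP}. It uses compactness only to obtain local coordinates whose size and $C^{2}$ bounds vary subexponentially along almost every orbit. We check that such coordinates exist on $\M$.

Let $\rho(x)>0$ be the least singular value of $\partial_{0}$. By Poincar\'e duality, the least singular value of $\partial_{1}^{*}$ is comparable to it. The maps $\partial_{0}$ and $\partial_{1}$ are the derivatives of the conjugation action and of the relator. Also, conjugation by $h\in\SU(n)$ moves $x$ by at least $\rho(x)$ times the distance from $h$ to the scalars. So the implicit function theorem gives slice coordinates of radius $\rho(x)^{C}/C$, in which the generators have $C^{2}$ norm at most $C\rho(x)^{-C}$. The difference $\log\rho(s_{1}x)-\log\rho(x)$ is bounded. By the ergodic theorem $\frac{1}{j}\log\rho(F^{j}z)$ converges as $j\to\pm\infty$, and by recurrence the limit is zero, as required.

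\subsection{Many orbit segments return}

Fix $\epsilon'>0$. We will prove Theorem \ref{thm:horse} with probability at least $1-3\epsilon'$ for large $k$.

Let $\mathbf{s},\mathbf{s}'$ be independent. The space $E^{s}$ depends only on the future and $E^{u}$ only on the past, so $E^{s}(\mathbf{s},x)$ and $E^{u}(\mathbf{s}',x)$ are almost surely transverse. By the theorems of Lusin and Egorov, we can choose a compact set $\mathcal{P}\subset\Omega\times\M$ and constants $\ell_{0},\alpha>0$ as follows.
\begin{itemize}
\item On $\mathcal{P}$ we have $\ell\leq\ell_{0}$. The Birkhoff averages of $\reg$ and of $\log|\det A_{z}|$ converge uniformly on $\mathcal{P}$, to $\int\reg\,d\nu$ and $\Lambda_{n}$.
\item With probability at least $1-\epsilon'$ in $(\mathbf{s},\mathbf{s}')$, the following set has measure at least $\frac{1}{2}$: the set of $x$ such that $(\mathbf{s},x),(\mathbf{s}',x)\in\mathcal{P}$ and the angle between $E^{s}(\mathbf{s},x)$ and $E^{u}(\mathbf{s}',x)$ exceeds $\alpha$.
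\end{itemize}

\begin{lem}\label{lem:return}
For all small $\delta>0$ there is $c>0$ such that, for large $k$ and with probability at least $1-3\epsilon'$, there is $G\subset\M$ with $\nu(G)\geq c$ and the following properties. For all $x,x'\in G$,
\begin{enumerate}
\item $(\mathbf{s},x)$ and $F^{k}(\mathbf{s},x)$ lie in $\mathcal{P}$;
\item $\dist(\phi_{k}x,x')<\delta$;
\item the angle between $E^{u}(F^{k}(\mathbf{s},x))$ and $E^{s}(\mathbf{s},x')$, compared by parallel transport, exceeds $\alpha/2$.
\end{enumerate}
\end{lem}

\begin{proof}
The bundle of $d$-planes over the projection of $\mathcal{P}$ to $\M$ is compact. Partition it into $I$ Borel cells of diameter much smaller than $\delta$. Let $\mathcal{A}_{i}$ be the set of $z\in\mathcal{P}$ with $E^{s}(z)$ in the $i$th cell, and define $\mathcal{B}_{j}$ in the same way using $E^{u}$. Write $\mathcal{A}_{i}(\mathbf{s}),\mathcal{B}_{j}(\mathbf{s})\subset\M$ for the fibers. Call $(i,j)$ admissible if the two cells contain planes over one point that make an angle greater than $\alpha$. With probability at least $1-\epsilon'$, some admissible pair has
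\begin{equation}\label{eq:cells}
\nu(\mathcal{A}_{i}(\mathbf{s}))\,\nu(\mathcal{B}_{j}(\mathbf{s}'))\geq(2I^{2})^{-2}.
\end{equation}
The shift is mixing. So for large $k$, (\ref{eq:cells}) holds for some admissible pair with $\mathbf{s}'=\sigma^{k}\mathbf{s}$, with probability at least $1-2\epsilon'$. We take $G=\mathcal{A}_{i}(\mathbf{s})\cap\phi_{k}^{-1}\mathcal{B}_{j}(\sigma^{k}\mathbf{s})$. It remains to show that for each $(i,j)$,
\[
\nu\left(\mathcal{A}_{i}(\mathbf{s})\cap\phi_{k}^{-1}\mathcal{B}_{j}(\sigma^{k}\mathbf{s})\right)-\nu(\mathcal{A}_{i}(\mathbf{s}))\,\nu(\mathcal{B}_{j}(\sigma^{k}\mathbf{s}))\to0\quad\text{in probability.}
\]
By approximation we may assume that the fibers depend on finitely many steps, and we condition on those steps. We then need $\E|\langle\phi_{m}f,f'\rangle|^{2}\to0$ as $m\to\infty$, for $f,f'\in L^{2}(\nu)$ of mean zero. This expectation equals $\langle\mathsf{P}^{m}(f\otimes\bar{f}),f'\otimes\bar{f'}\rangle$, where $\mathsf{P}$ is the Markov operator of $\mu$ on $\M\times\M$. On functions of mean zero, $\mathsf{P}$ is a self-adjoint contraction, and by weak mixing it has no eigenvalue $\pm1$. So its powers tend to zero strongly.
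\end{proof}

\subsection{Proof of Theorem \ref{thm:horse}}

Let $r>0$ be small in terms of $\ell_{0},\alpha,\lambda$. Let $\delta$ be small in terms of $r$, and take $G$ from Lemma \ref{lem:return}. For $x\in G$ write $z=(\mathbf{s},x)$ and $z_{j}=F^{j}z$, and put $m_{j}=\min(j,k-j)$. By (C1), $\ell(z_{j})\leq\ell_{0}e^{\kappa m_{j}}$. Define the \emph{tube} of $x$ to be the compact set of $y$ such that
\[
\phi_{j}y=\Psi_{z_{j}}(u_{j},w_{j})\quad\text{with}\quad|(u_{j},w_{j})|\leq re^{-\lambda m_{j}},\qquad0\leq j\leq k.
\]
On these smaller boxes, (C3) gives $\mathrm{Lip}(e_{z_{j}})\leq\ell_{0}r$.

\emph{Step 1: one segment.} Prescribe $u_{k}=a$ and $w_{0}=b$, with $|a|,|b|\leq r$. Write the orbit equations as
\[
u_{j}=A_{z_{j}}^{-1}\left(u_{j+1}-e_{z_{j}}^{u}(u_{j},w_{j})\right),\qquad w_{j+1}=B_{z_{j}}w_{j}+e_{z_{j}}^{s}(u_{j},w_{j}).
\]
The right hand sides define a contraction of the ball of radius $r$ for the norm $\max_{j}e^{\lambda m_{j}}|(u_{j},w_{j})|$. So exactly one point of the tube has the boundary data $(a,b)$. Comparing with the case $e_{z_{j}}=0$, we see that the map $(a,b)\mapsto(u_{0},w_{k})$ vanishes at $0$ and has Lipschitz constant at most $e^{-2\lambda k}+C\ell_{0}r$.

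\emph{Step 2: joining segments.} For $x,x'\in G$ let $\Theta=\Psi_{z'}^{-1}\Psi_{z_{k}}$. By Lemma \ref{lem:return}, $|\Theta(0)|\leq\ell_{0}\delta$, and the unstable-to-unstable block of $D\Theta(0)$ is invertible. The norm of its inverse, and the $C^{2}$ norm of $\Theta$ near $0$, are bounded in terms of $\ell_{0}$ and $\alpha$. So near $0$ the equation
\[
\Theta(a,w_{k})=(u'_{0},b')
\]
determines $(a,b')$ as a $C_{2}$-Lipschitz function of $(u'_{0},w_{k})$, of size at most $C_{2}\delta$ at the origin. Here $C_{2}$ depends only on $\mathcal{P}$, $\ell_{0}$ and $\alpha$. We choose $r$ and $\delta$ so that $C_{2}(e^{-2\lambda k}+C\ell_{0}r)\leq\frac{1}{2}$ for large $k$, and $C_{2}\delta\leq r/2$.

Given a sequence $(x^{(i)})_{i\in\Z}$ in $G$, composing the two steps gives a contraction of the set of sequences $(a_{i},b_{i})$ bounded by $r$. Its fixed point is the unique $\phi_{k}$-orbit whose $i$th point lies in the tube of $x^{(i)}$ for all $i$. By uniqueness, the constant sequence $x$ gives a fixed point $y(x)$ of $\phi_{k}$. The linearized system is also a contraction, so $D\phi_{k}$ at $y(x)$ has no non-zero bounded orbit. Thus $y(x)$ is hyperbolic.

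\emph{Step 3: counting.} Call $x,x'\in G$ \emph{close} if $\dist(\phi_{j}x,\phi_{j}x')<\ell_{0}^{-2}e^{-2\kappa m_{j}}$ for all $0\leq j\leq k$. In that case, by (C2), the orbit segment of $x'$ stays in the charts along the orbit of $x$.

We bound the measure of the set of points that stay in these charts. Fix the initial stable coordinate. The remaining part of this horizontal slice is mapped at each step to a $1$-Lipschitz graph over the unstable coordinate. In that coordinate the step is injective and has Jacobian at least $(1-\kappa)^{d}|\det A_{z_{j}}|$. Integrating over the slices, the set has measure at most $e^{-(\Lambda_{n}-C\kappa)k}$ for large $k$. So a maximal set $G'\subset G$ containing no close pair has
\[
|G'|\geq c\,e^{(\Lambda_{n}-C\kappa)k}\geq e^{(\Lambda_{n}-\epsilon)k}.
\]

If $y$ is in the tube of $x$, then for $r$ and $\kappa$ small,
\[
\dist(\phi_{j}y,\phi_{j}x)\leq\ell_{0}re^{(\kappa-\lambda)m_{j}}\leq\tfrac{1}{3}\ell_{0}^{-2}e^{-2\kappa m_{j}}.
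\]
Hence points in the tubes of different elements of $G'$ are at distance at least $\frac{1}{3}\ell_{0}^{-2}e^{-\kappa k}>e^{-\epsilon k}$ at some time. In particular the tubes are disjoint. The function $\reg$ is Lipschitz, so its averages along $x$ and $y(x)$ differ by $O(1/k)$. Thus $\mathcal{X}=\{y(x):x\in G'\}$ has the required properties. The orbits that stay in the union of the tubes form a compact invariant set, and by Step 2 the itinerary maps it onto the full shift. \qed

\section{The number of regular fixed points}

\subsection{An upper bound}\label{ss:upper}

\begin{prop}\label{prop:upper}
For any $\epsilon>0$ there are $\eta_{0}>0$ and $n_{0}$ such that, for $\eta<\eta_{0}$ and each $n\geq n_{0}$, a.a.s.
\[
\log\mathcal{R}(n,k,\eta)\leq\left(\frac{v}{6\pi}+\epsilon\right)n^{2}k.
\]
\end{prop}

\begin{proof}
Lift each element of the support of $\mu$ to an automorphism of the free group on the standard generators that preserves the conjugacy class of the relator. These lifts act smoothly on $\SU(n)^{2g}$ and preserve the compact set $\Hom(\Gamma,\SU(n))$. In this proof we work in $\SU(n)^{2g}$, and $C$ does not depend on $n$ or on the block length $L$ introduced next.

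Let $\psi$ be a product of $L$ lifts. Its derivative at $x\in\Hom(\Gamma,\SU(n))$ is a matrix $J_{\psi}$ over $\Z[\Gamma]$, evaluated in $\Ad\,x$. With $\chi$ as in \S\S\ref{ss:approx} and $0<\beta<1$, define a continuous family of inner products by
\[
G_{x}\eqdf1+(\beta^{2}-1)\chi(\partial_{0}\partial_{0}^{*})+(\beta^{-2}-1)\chi(\partial_{1}^{*}\partial_{1}),
\]
and let
\[
S_{\psi}(x)\eqdf\tau\log^{+}\left|G_{\psi x}^{1/2}J_{\psi}G_{x}^{-1/2}\right|.
\]

Consider the same quantity for $V=\ell^{2}\Gamma$. The map $J_{\psi}$ respects the filtration $\mathrm{im}\,\partial_{0}\subset\ker\partial_{1}\subset V^{2g}$. The weights multiply its off-diagonal blocks by $\beta$ or $\beta^{2}$. The first and last diagonal blocks become unitaries when transported by $\partial_{0}$ and $\partial_{1}$, so their norms are at most $C$. The middle block is the action of $\psi$ on $H$, in a norm comparable to $\|\cdot\|_{o}$. So for $\beta=\beta(L)$ small, the quantity is at most $P(\psi^{-1}o)+C$.

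All the operators involved are approximable. Hence there are $\eta'>0$ and $n_{0}$, depending on $L$, such that for each of the finitely many $\psi$,
\begin{equation}\label{eq:block}
S_{\psi}(x)\leq P(\psi^{-1}o)+C\qquad\text{if }n\geq n_{0}\text{ and }\reg(x)\leq\eta'.
\end{equation}
For all $x$ and $n$ we have $S_{\psi}(x)\leq C_{L}$.

Fix $n\geq n_{0}$ and let $\delta=e^{-2\eta k}$. A \emph{cell} is the part of $\Hom(\Gamma,\SU(n))$ in the $G_{x}$-ball of radius $\delta$ about one of its points $x$, in exponential coordinates. The whole space is covered by $O_{n,L}(\delta^{-2gD})$ cells. An ellipsoid in $\R^{2gD}$ with semi-axes $\lambda_{i}$ is covered by $C^{D}\prod_{i}\max(1,\lambda_{i})$ balls of radius $\frac{1}{4}$. Since $\delta\to0$, for large $k$ the image under $\psi$ of the cell centered at $x$ is covered by $\exp(D(S_{\psi}(x)+C))$ cells. Fix such coverings.

Cut the walk into blocks $\psi_{1},\ldots,\psi_{\lfloor k/L\rfloor}$ of length $L$. Each point then has an itinerary of cells at the times $0,L,2L,\ldots$. For large $k$, two points with the same itinerary are not $\eta$-distinct. If a point is $\eta$-regular, at most $2\eta k/\eta'$ of the centers in its itinerary have $\reg>\eta'$. We sum over the at most $2^{1+k/L}$ possible sets of such times and use (\ref{eq:block}). This gives
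\[
\frac{\log\mathcal{R}(n,k,\eta)}{Dk}\leq\frac{1}{k}\sum_{i}P(\psi_{i}^{-1}o)+\frac{C}{L}+4g\eta+\frac{2\eta C_{L}}{\eta'}+o(1).
\]
By the law of large numbers, the first term tends to $\E[P(Y_{L})]/L$. By \S\S\ref{ss:lyap}, this tends to $v/6\pi$ as $L\to\infty$. Choose $L$ large and then $\eta_{0}$ small.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:main}, \ref{thm:sharp} and \ref{thm:entropy}}

Recall that $\Vol(X_{\phi_{k}})/k\to v>0$. By Theorems \ref{thm:lyap} and \ref{thm:horse}, for each large $n$ there is a.a.s.\ a set $\mathcal{X}$ of hyperbolic fixed points of $\phi_{k}$ with
\[
\log|\mathcal{X}|\geq\left(\frac{1}{6\pi}-\epsilon\right)n^{2}\Vol(X_{\phi_{k}}).
\]

A fixed point $x$ extends to a representation of $\pi_{1}(X_{\phi_{k}})=\Gamma\rtimes\Z$, by sending the generator of $\Z$ to an intertwiner in $\SU(n)$. The extension is irreducible, and different fixed points give non-conjugate extensions. Since $H^{0}(\Gamma,\Ad\,x)=0$, the Wang sequence identifies the first adjoint cohomology of the extension with $\ker(1-D\phi_{k})$ on $T_{x}\M$. This kernel is zero by hyperbolicity. This proves Theorem \ref{thm:main}.

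The full shift on $\mathcal{X}$ has entropy $\log|\mathcal{X}|$, which proves Theorem \ref{thm:entropy}.

The upper bound in Theorem \ref{thm:sharp} is Proposition \ref{prop:upper}. For the lower bound, use (\ref{eq:reg}) to take $n$ so large that $\int\reg\,d\nu<\eta/2$, and apply Theorem \ref{thm:horse} with a parameter smaller than $\eta/2$. The points of $\mathcal{X}$ are then $\eta$-regular and pairwise $\eta$-distinct. \qed

\end{document}
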